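\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{On big pieces and rectifiability of Loewner traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ga$ be a slit in the upper half-plane with Loewner driving function $\la$. We first prove that the length of $\ga$, finite or not, is the integral of a conformal speed, and we estimate this speed by a square function of $\la$. We then prove that a quasi-slit contains \emph{uniform big pieces of chord-arc curves} if and only if $\la$ is a \emph{regular} Lip(1/2) function, that is, has a half-order derivative in BMO. In particular, chord-arc slits have regular driving functions. Conversely, a regular function of small norm generates a chord-arc slit, and asymptotically smooth slits are characterized by the corresponding vanishing condition. This is the chord-arc counterpart of the theorem of D.~Marshall and S.~Rohde on quasi-slits.
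\end{abstract}
\maketitle

\section{Introduction}

Loewner's equation encodes a slit $\ga$ in the upper half-plane by a real function of time, its driving function $\la$. A basic theorem of D.~Marshall and S.~Rohde \cite{MR} says that quasi-slits are driven by Lip(1/2) functions, and that Lip(1/2) functions of small norm generate quasi-slits. J.~Lind \cite{Li} showed that the sharp threshold is 4. Quasi-slits are in general fractal, and one is led to ask which driving functions generate rectifiable curves and, in scale invariant form, which generate chord-arc curves.

These questions are the subject of this paper. Here are rough statements of the results. The precise ones are in Section \ref{s3}.

{\setlength{\leftmargini}{70pt}
\begin{enumerate}
\item[\underline{Theorem 1}:] \emph{The length of every slit is $\int v\,dt$, where $v$ is computed from $\la$ by an ordinary differential equation. If $\la$ is Lip(1/2), then
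$$\log\big(\sqrt t\,v(t)\big)\approx\int_0^t\frac{|\la(t)-\la(s)|^2}{(t-s)^2}\,ds.$$}
\item[\underline{Theorem 2}:] \emph{A quasi-slit contains uniform big pieces of chord-arc curves if and only if $\la$ has a half-order derivative in BMO.}
\smallskip
\item[\underline{Theorem 3}:] \emph{Every chord-arc slit has such a driving function, and every such function of small norm generates a chord-arc slit. Asymptotically smooth slits correspond exactly to the vanishing version of the condition.}
\end{enumerate}}

Let us compare this with earlier work. Above the critical exponent 1/2, C.~Wong \cite{Wo} and Lind and Tran \cite{LT} proved that the trace is, apart from borderline cases, half a derivative smoother than $\la$. Rohde and Wang \cite{RW} proved a converse. At the critical scaling, Rohde, Tran and Zinsmeister \cite{RTZ} gave a Dini-type condition under which the trace is a Lipschitz graph, and Shekhar, Tran and Wang \cite{STW} treated a class of functions of bounded variation. Friz and Shekhar \cite{FS} proved that $\la'\in L^2$ implies rectifiability, and Y.~Wang \cite{Wa} identified the loops with $\la'\in L^2$ as the Weil--Petersson quasicircles. All these conditions describe special families of rectifiable curves. To our knowledge, it has remained open to find the space of driving functions that corresponds to chord-arc curves, and to find necessary and sufficient conditions of matching form for rectifiability.

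The condition in Theorem 2 comes from the heat equation. Lewis and Murray \cite{LM} proved that a half-order time derivative in BMO gives $L^p$ solvability of the Dirichlet problem above a parabolic Lipschitz graph, and it was shown to be necessary in \cite{BHMN}. The geometric class in Theorem 2 is that of Bishop and Jones \cite{BJ}, which describes the quasidiscs whose Riemann map $f$ has $\log f'\in BMOA$; see also \cite{AZ}.

Theorem 2 is motivated by the parabolic David--Jerison theorem of Bortz, Hoffman, Hofmann, Luna-Garcia and Nystr\"om \cite{BHHLN}, which builds on \cite{DJ}. Those authors first upgrade a geometric hypothesis to one that is synchronized in time. They then select a big piece on which a square function is bounded, and they transfer a Carleson estimate across this piece by summing over the Whitney cubes of its complement. Our proof has some loosely analogous steps. In our setting the analogue of synchronization is that a piece of the curve which is big in length must also be big in capacity time. This is Proposition \ref{sync}. The reason it holds is particular to Loewner's equation: by Bieberbach's inequality, the average speed of the tip can essentially only increase on passing to smaller scales, so the Whitney sum produces an $A_1$ weight.

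For Theorem 1 we use the reverse Loewner flow. Formulas for the derivative related to \eqref{speedid} appear in \cite{Wo} and \cite{FS}, and the speed $v$ is related to the quantities attached to tips by Carleson and Makarov \cite{CM}. We stress that the criterion $v\in L^1$ is exact, whereas its explicit form, Corollary \ref{explicit}, is exact only up to the constant in an exponent.

Section \ref{s2} contains the definitions and the results we quote, and Section \ref{s3} the precise statements. Sections \ref{s4}, \ref{s5} and \ref{s6} treat length, big pieces and small constants, in that order. Section \ref{s7} gives two counterexamples.

\section{Preliminaries and geometrical notions}\label{s2}

We write $\HH$ for the upper half-plane and $\ell$ for length. Throughout, $\la:[0,T]\to\R$ is continuous, $\la(0)=0$, and $I=[a,b]$ is a subinterval of $[0,T]$.

\subsection{Loewner chains}
The standard facts in this subsection can be found in \cite[Chapters 3 and 4]{La}. The solution of
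$$\partial_tg_t(z)=\frac2{g_t(z)-\la(t)},\qquad g_0(z)=z,$$
maps a domain $H_t\subset\HH$ conformally onto $\HH$. A \emph{slit} is a simple curve $\ga$ with $\ga(0)=0$ and $\ga(0,T]\subset\HH$. It is \emph{generated} by $\la$ if $H_t=\HH\setminus\ga(0,t]$. Every slit, parametrized so that $\ga(0,t]$ has half-plane capacity $2t$, is generated by a unique $\la$. For $a\le t$ put
$$F_{a,t}(z)=g_a\big(g_t^{-1}(\la(t)+z)\big)-\la(a),\qquad F_t=F_{0,t}=F_a\circ F_{a,t}.$$
For fixed $t$ and $z$, the function $Z(u)=F_{t-u,t}(z)$ satisfies
\begin{equation}\label{flow}
Z(u)=z+\xi(u)-\int_0^u\frac2Z,\qquad \log\partial_zZ(u)=\int_0^u\frac2{Z^2},
\end{equation}
where $\xi(u)=\la(t)-\la(t-u)$.

Suppose that $\la$ generates a slit $\ga$. Then $\ga_a(t):=g_a(\ga(t))-\la(a)$, $t\ge a$, is the slit generated by $\la(a+\cdot)-\la(a)$. The map $F_{a,t}$ is continuous on $\overline\HH$, $F_{a,t}(0)=\ga_a(t)$, and $\ga=F_a\circ\ga_a$. If $R=\max_I|\ga_a|$, then
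\begin{equation}\label{rad}
R\ge\sqrt{2|I|},\qquad \im\ga_a(b)\le2\sqrt{|I|},\qquad |\la(b)-\la(a)|\le4R.
\end{equation}
We set
$$d(I)=\diam\ga(I),\qquad m(I)=d(I)/|I|.$$

\subsection{Distortion and speed}
Besides Koebe's theorems, we use two sharp inequalities for a univalent function $F$ in $\HH$:
\begin{gather}
\Big|\frac{iyF''(iy)}{F'(iy)}+1\Big|\le2,\label{bieb}\\
|F(z)-F(w)|^2\le|F'(z)F'(w)|\frac{|z-w|^2|z-\bar w|^2}{4\im z\im w}.\label{twopt}
\end{gather}
The first is Bieberbach's inequality, and $iyF''(iy)/F'(iy)=1$ occurs only for $F(w)=cw^2+c'$. The second is the invariant form of Loewner's bound $|g'(\zeta)|\ge1-|\zeta|^{-2}$ for normalized univalent functions in $|\zeta|>1$. See \cite{D}.

\begin{definition}{\bf (Conformal speed).}
For $a\le t$ and $y>0$ let $v_y(a,t)=2|F_{a,t}'(iy)|/y$. By \eqref{bieb}, this quantity is non-increasing in $y$. We define
$$v(a,t)=\lim_{y\downarrow0}v_y(a,t)\in(0,\infty],$$
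and we abbreviate $v_y(t)=v_y(0,t)$ and $v(t)=v(0,t)$.
\end{definition}

\subsection{Regular Lip(1/2) functions}
Let
$$S(a,t)^2=\int_a^t\frac{|\la(t)-\la(s)|^2}{(t-s)^2}\,ds,\qquad
\si(a,t)=\sup_{a\le s<t}\frac{|\la(t)-\la(s)|}{\sqrt{t-s}}.$$
We write $S(t)=S(0,t)$, and $\si=\sup_t\si(0,t)$ is the Lip(1/2) norm of $\la$.

\begin{definition}{\bf (Regular driving functions).}
We call $\la$ \emph{regular} if
$$\|\la\|_*^2:=\sup_{I=[a,b]}\frac1{|I|}\int_IS(a,t)^2\,dt<\infty.$$
We call it \emph{vanishing regular} if, moreover, these averages tend to $0$ uniformly as $|I|\to0$.
\end{definition}

By Campanato's criterion, $\si\le C\|\la\|_*$. By Strichartz \cite[Theorem 3.3]{St}, $\la$ is regular if and only if its extension to $\R$ by constants has a half-order derivative in BMO.

\subsection{Quasi-slits and chord-arc slits}
A slit is a \emph{$K$-quasi-slit} if it is the image of $[0,i]$ under a $K$-quasiconformal self-map of $\HH$ fixing $\infty$. This is quantitatively equivalent to being a quasi-arc that meets $\R$ non-tangentially, that is, to
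\begin{equation}\label{turn}
d(I)\le K_0|\ga(b)-\ga(a)|,\qquad d([0,t])\le K_0\im\ga(t)
\end{equation}
for all $I$ and $t$; see \cite{MR}. Lind's theorem \cite{Li} states that $\la$ generates a quasi-slit whenever $\si<4$.

An arc is \emph{$L$-chord-arc} if the length of each subarc is at most $L$ times its chord. The \emph{excess} of an arc $A$ is $e(A)=1-(\text{chord of }A)/\ell(A)$.

\begin{definition}{\bf (Chord-arc slits).}
Double the slit $\ga$ by setting $\Ga(t)=\ga(t)$ and $\Ga(-t)=\overline{\ga(t)}$ for $0\le t\le T$. Let $e_*(\ga)$ be the supremum of $e(A)$ over the subarcs $A$ of $\Ga$. We call $\ga$ a \emph{chord-arc slit} if $e_*(\ga)<1$. We call it \emph{asymptotically smooth} if $e(A)\to0$ uniformly as $\diam A\to0$.
\end{definition}

The last notion is due to Pommerenke \cite{P}. Asymptotically smooth slits are chord-arc by compactness, and chord-arc slits are quasi-slits by \eqref{turn}.

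\begin{definition}{\bf (Uniform big pieces).}
A slit $\ga$ contains \emph{uniform big pieces of chord-arc curves} if there are $\theta,L>0$ such that, for every $I$, some $L$-chord-arc arc $\Sigma$ satisfies $\mathcal H^1(\ga(I)\cap\Sigma)\ge\theta\,d(I)$.
\end{definition}

We shall also use MacManus's theorem \cite{Mac}: a bi-Lipschitz map from a subset of $\R$ into $\mathbb C$ extends to a bi-Lipschitz map of $\mathbb C$, with a constant depending only on the original one.

\section{Statement of main results}\label{s3}

We begin with the speed. No geometric hypothesis is needed here.

\begin{theorem}\label{speed}
For every continuous $\la$ and all $a<t$,
$$\frac{S(a,t)^2}{(4+2\si(a,t)^2)^2}\le\log\big(\sqrt{t-a}\,v(a,t)\big)\le\frac{S(a,t)^2}4+\min\Big\{\frac12,\frac{S(a,t)^2}8\Big\}.$$
The left side is read as $0$ if $\si(a,t)=\infty$.
\end{theorem}

\begin{theorem}\label{length}
For every slit $\ga$ and every $I$ we have $\ell(\ga(I))=\int_Iv(t)\,dt$ in $(0,\infty]$. If $\ga$ is rectifiable, then arc length and capacity time are mutually absolutely continuous, and $S(t)<\infty$ for almost every $t$.
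\end{theorem}

These two theorems, with Lind's theorem for the last assertion, immediately give the following criterion.

\begin{corollary}\label{explicit}
Let $\mathcal E(c)=\int_0^Tt^{-1/2}\exp(cS(t)^2)\,dt$. A slit with $\mathcal E(1/4)<\infty$ is rectifiable. A rectifiable slit with $\si<\infty$ has $\mathcal E((4+2\si^2)^{-2})<\infty$. In particular, for $\la$ in Lip(1/2), the function $\ep\la$ generates a rectifiable slit for some $\ep>0$ if and only if $\mathcal E(c)<\infty$ for some $c>0$.
\end{corollary}

Our main result on big pieces is as follows.

\begin{theorem}\label{main}
For a $K$-quasi-slit $\ga$ the following are equivalent, with constants depending only on one another and on $K$.
\begin{enumerate}
\item[(i)] $\la$ is regular.
\item[(ii)] For every $\ep\in(0,1)$ there is $L$ such that every $I$ contains a compact set $G$, with $|G|\ge(1-\ep)|I|$, on which $\ga/m(I)$ is $L$-bi-Lipschitz.
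\item[(iii)] $\ga$ contains uniform big pieces of chord-arc curves.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{decomp}
For every quasi-slit, $\ga(\{S<\infty\})$ is countably rectifiable and $\ga(\{S=\infty\})$ is purely unrectifiable. The whole curve is purely unrectifiable if and only if $S=\infty$ almost everywhere.
\end{corollary}

For chord-arc slits themselves we prove the next theorem.

\begin{theorem}\label{ca}
\begin{enumerate}
\item[(i)] The driving function of a chord-arc slit is regular.
\item[(ii)] There is an absolute $\ep_0>0$ with the following property. If $\|\la\|_*\le\ep_0$, or if $\la$ generates a slit with $e_*\le\ep_0$, then $\la$ generates a chord-arc slit $\ga$, and $e_*(\ga)\approx\|\la\|_*^2$ with absolute constants.
\item[(iii)] $\la$ generates an asymptotically smooth slit if and only if it is vanishing regular.
\end{enumerate}
\end{theorem}

Thus $\la$ is regular exactly when $\ep\la$ generates a chord-arc slit for some $\ep>0$.

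We record an application. By \cite{LM} and \cite{BHMN}, the $L^p$ Dirichlet problem for the heat equation above the graph of a Lip(1,1/2) function is solvable for some $p<\infty$ if and only if that function has a half-order time derivative in parabolic BMO. Combined with Theorem \ref{main}, this gives the following.

\begin{corollary}
Let $\la$ generate a quasi-slit $\ga$, and extend $\la$ to $\R$ by constants. The $L^p$ Dirichlet problem for the heat equation in $\{(x_1,x_2,t):x_2>\la(t)\}$ is solvable for some $p<\infty$ if and only if $\ga$ contains uniform big pieces of chord-arc curves.
\end{corollary}

\section{Proof of the theorems on length}\label{s4}

\subsection{Proof of Theorem \ref{speed}}
We may take $a=0$. Fix $y>0$ and let $Z=X+iY$ solve \eqref{flow} with $z=iy$. For $0\le u\le t$ introduce
$$P=\xi-X,\qquad k=\frac{X^2}{|Z|^2},\qquad r=u+\frac{y^2}4,\qquad p=\frac{Y^2}{4r}.$$
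Then $P(0)=0$, $p(0)=1$, and
\begin{equation}\label{odes}
P'=\frac{2X}{|Z|^2},\qquad \frac{Y'}Y=\frac2{|Z|^2},\qquad (Y^2)'=4(1-k),\qquad rp'=1-k-p.
\end{equation}
In particular $0<p\le1$. With all integrals taken over $[0,t]$, set
$$J=\int P'^2,\qquad A=\int\frac kr,\qquad q=1-p(t),\qquad D=-\log p(t).$$
Note that $D\ge q$ and that $q=r(t)^{-1}\int k\le\min\{1,A\}$. Since $\re(2/Z^2)=P'^2-Y'/Y$, \eqref{flow} gives $v_y(t)=2e^J/Y(t)$. That is,
\begin{equation}\label{speedid}
\log\big(\sqrt{t+y^2/4}\;v_y(t)\big)=J+D/2\ge0.
\end{equation}

For the upper bound, note that $P'^2=k(1-k)/(rp)$ and $k=1-p-rp'$. Hence
$$A-J=-\int\frac{kp'}p=-\int\frac{(1-p)p'}p+\int\frac{rp'^2}p\ge D-q\ge0.$$
Next, $\xi P'=PP'+2k$, and integration by parts shows that $\int PP'/r\ge0$. Therefore
$$\frac{S(t)^2}4\ge\int\frac{\xi^2}{4r^2}\ge\int\Big(\frac{\xi P'}r-P'^2\Big)\ge2A-J\ge A.$$
It follows that
$$J+\frac D2\le A+q-\frac D2\le A+\frac q2\le\frac{S(t)^2}4+\min\Big\{\frac12,\frac{S(t)^2}8\Big\}.$$

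For the lower bound let $\si_t=\si(0,t)<\infty$. The equation $P'=2|Z|^{-2}(\xi-P)$ shows that $|P(u)|\le\max_{[0,u]}|\xi|$. Thus
\begin{equation}\label{Xbd}
|X(u)|\le2\si_t\sqrt u,\qquad |Z|^2\le4(1+\si_t^2)r.
\end{equation}
So $|X|/r=|P'||Z|^2/(2r)\le2(1+\si_t^2)|P'|$. Hardy's inequality gives $\|P/r\|_2\le2\|P'\|_2$. Adding the two estimates, we get $\|\xi/r\|_2\le(4+2\si_t^2)\sqrt J$. Both bounds now follow from \eqref{speedid} as $y\to0$. \qed

\subsection{Proof of Theorem \ref{length}}
We need three lemmas, in which $\ga$ is an arbitrary slit and the constants are absolute.

\begin{lemma}\label{beur}
If $0<y\le\max_I|\ga_a|$, then $d(I)\gtrsim y^2v_y(a)$.
\end{lemma}

\begin{proof}
Start two independent Brownian motions at $iy/2$. With probability at least $c$, both stay in $\{y/4<|w|<3y/4\}$ until they leave $\HH$, and they leave on opposite sides of $0$. One of them then meets $\ga_a(I)$. By conformal invariance, Brownian motion from $F_a(iy/2)$ comes within $d(I)$ of $\ga(a)$ before leaving $H_a$ with probability at least $c/2$. The estimates of Beurling and Koebe give $d(I)\gtrsim|F_a(iy/2)-\ga(a)|\gtrsim y|F_a'(iy)|$.
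\end{proof}

\begin{lemma}\label{diff}
If $\ga$ is differentiable at $t\in(0,T)$, then $|\ga'(t)|=v(t)$ and $S(t)<\infty$.
\end{lemma}

\begin{proof}
By \eqref{rad} and Lemma \ref{beur}, $v_{\sqrt h}(t)\lesssim m([t,t+h])$. Hence $0<v(t)\lesssim|\ga'(t)|$. Put $\kappa=v(t)/(4|\ga'(t)|)$ and
$$G_h(w)=\frac{F_t(\sqrt h\,w)-\ga(t)}{h\ga'(t)}.$$
For $s>0$ we have $|G_h'(is)|\uparrow2\kappa s$ as $h\downarrow0$, and so $|G_h(is)|\le\kappa s^2$. The $G_h$ therefore form a normal family. By the case of equality in \eqref{bieb}, each limit is $cw^2$ with $|c|=\kappa$.

The map $G_h$ omits the value $(\ga(t-h)-\ga(t))/(h\ga'(t))$, which tends to $-1$. By Hurwitz's theorem the limit omits $-1$, so $c=-\kappa$. Since $(\ga(t+h)-\ga(t))/(h\ga'(t))\to1$, Hurwitz's theorem also gives
$$\ga_t(t+h)/\sqrt h\to i/\sqrt\kappa.$$
The arcs $s\mapsto\ga_t(t+sh)/\sqrt h$, $0\le s\le1$, have half-plane capacity $2$. They converge uniformly to a vertical segment of capacity $1/(2\kappa)$. Capacity is continuous under kernel convergence of uniformly bounded hulls, so $\kappa=1/4$. This means that $|\ga'(t)|=v(t)$.

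Now let $I=[t-u,t]$ and $R=\max_I|\ga_{t-u}|$. Lemma \ref{beur} and \eqref{speedid} give $R^2(T+R^2)^{-1/2}\lesssim d(I)=O(u)$, whence $R=O(\sqrt u)$ as $u\to0$. By \eqref{rad}, $\si(0,t)<\infty$. Theorem \ref{speed} then shows that $S(t)<\infty$.
\end{proof}

\begin{lemma}\label{ac}
We have $|\ga(b)-\ga(a)|\lesssim\int_a^bv$.
\end{lemma}

\begin{proof}
For $z\in H_t$ let $W=g_t(z)-\la(t)$. The conformal radius $\rho_t(z)=2|F_t'(W)|\im W$ lies between $\dist(z,\partial H_t)$ and $4\dist(z,\partial H_t)$. Loewner's equation gives
$$-\partial_t\rho_t=4\rho_t(\im W)^2/|W|^4.$$
Apply \eqref{twopt} to $F_t$ at the points $iy$ and $W$, and let $y\to0$. We obtain
$$|z-\ga(t)|^2\le\frac{v(t)\rho_t|W|^4}{16(\im W)^2}.$$
Consequently
\begin{equation}\label{radius}
-\partial_t\rho_t(z)\le\frac{\rho_t(z)^2}{4|z-\ga(t)|^2}\,v(t)\le4v(t).
\end{equation}

Fix $a'\in(a,b)$. Choose $N$ so large that $\delta=|\ga(b)-\ga(a')|/N$ is less than $\dist(\ga[a',b],\partial H_a)$. Pick $z_1,\dots,z_N\in\ga[a',b]$ whose projections onto the line through $\ga(a')$ and $\ga(b)$ are spaced $\delta$ apart. Each function $\min\{\rho_t(z_j),\delta\}$ decreases from $\delta$ to $0$ between time $a$ and the time at which $z_j$ is reached. By \eqref{radius},
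$$N\delta\le\int_a^bv(t)\sum_j\min\Big\{4,\frac{\delta^2}{4|z_j-\ga(t)|^2}\Big\}\,dt.$$
The sum is bounded by an absolute constant because of the spacing. Let $a'\downarrow a$.
\end{proof}

If $\ga(I)$ is rectifiable, then $\ga$ is differentiable almost everywhere on $I$, and Lemma \ref{diff} gives $\int_Iv=\int_I|\ga'|<\infty$. If $\int_Iv<\infty$, then $\ga$ is absolutely continuous on $I$ by Lemma \ref{ac}, so $\ell(\ga(I))=\int_I|\ga'|=\int_Iv$. This proves the formula in all cases. The other assertions follow from $v>0$ and Lemma \ref{diff}. \qed

\section{The proof of Theorem \ref{main} and Corollary \ref{decomp}}\label{s5}

In this section $\ga$ is a $K$-quasi-slit, and implicit constants may depend on $K$.

\subsection{Average speeds}

\begin{lemma}\label{qs}
We have $\si\lesssim1$, and there are $c,\alpha>0$ such that the following hold for $t\in I$ and $I'\subset I$.
\begin{enumerate}
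\item[(a)] $m(I)\approx v_{\sqrt{|I|}}(t)$. Hence $m(I)\lesssim m(I')$ and $m(I)\lesssim v(t)$.
\item[(b)] If $t>a$, then $\exp(cS(a,t)^2)\lesssim v(t)/m([a,t])\lesssim\exp(S(a,t)^2/4)$.
\item[(c)] $d(I')\lesssim(|I'|/|I|)^\alpha d(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first paragraph is in essence contained in \cite{MR}. Write $\ga[0,T]=\varphi([0,i])$ with $\varphi$ a $K$-quasiconformal map, and let $\ga(a)=\varphi(i\beta)$. Extended by reflection, $\varphi$ is quasisymmetric on $\mathbb C$, so $d(I)\approx\dist(\ga(b),\partial H_a)$. The map $z\mapsto F_a^{-1}(\varphi(\sqrt{z^2-\beta^2}))$ shows that $\ga_a$ is again a $K$-quasi-slit. By \eqref{turn} and \eqref{rad},
\begin{equation}\label{cone}
\max_I|\ga_a|\approx\im\ga_a(b)\approx y:=\sqrt{|I|},
\end{equation}
and $\si\lesssim1$. Koebe's theorems now give
\begin{equation}\label{dI}
d(I)\approx y|F_a'(\ga_a(b))|\approx y|F_a'(iy)|.
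\end{equation}

For $t\in I$, \eqref{flow} gives $|\log F_{a,t}'(iy)|\le2$. By \eqref{Xbd}, the point $F_{a,t}(iy)$ is at bounded hyperbolic distance from $iy$. Thus $|F_t'(iy)|\approx|F_a'(iy)|$. With \eqref{dI} and the monotonicity of $v_y$, this proves (a).

By the chain rule and \eqref{dI},
$$v(t)=v(a,t)|F_a'(\ga_a(t))|\approx m([a,t])\sqrt{t-a}\,v(a,t).$$
So (b) follows from Theorem \ref{speed}.

For (c), suppose that $|I|\ge2^{n+2}|I'|$. On one side of $I'$ we can place consecutive intervals $I_1,\dots,I_n\subset I$ with $|I_j|=2^j|I'|$. The convex hull of $I'\cup I_j$ has length at most $2|I_j|$, so $d(I_j)\gtrsim d(I')$ by (a). By \eqref{turn}, the images of the far endpoints of the $I_j$ are at mutual distances $\gtrsim d(I')$. They lie in a disc of radius $d(I)$, so $n\lesssim(d(I)/d(I'))^2$. Hence $d(I')\le d(I)/2$ once $n\ge n_0(K)$, and iteration gives (c).
\end{proof}

\subsection{Synchronizing a big piece}
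A chord-arc curve need not visit its common points with $\ga$ in the order of time. The next lemma shows that this costs only a constant.

\begin{lemma}\label{order}
Let $\Sigma$ be an $L$-chord-arc arc, and let $t_0<\dots<t_N$ be points of $I$ with $\ga(t_j)\in\Sigma$. Then $\sum_jd([t_{j-1},t_j])\le K_0L\,d(I)$.
\end{lemma}

\begin{proof}
List the points $\ga(t_j)$ in their order along $\Sigma$, and let $l_1,\dots,l_N$ be the distances between neighbours. Then $\sum l_j\le L\,d(I)$. Suppose that $n$ of the numbers $d([t_{j-1},t_j])$ exceed $K_0\rho$. The corresponding intervals divide the points into $n+1$ groups. By \eqref{turn}, points in different groups are more than $\rho$ apart. So at least $n$ of the $l_j$ exceed $\rho$. Integrate over $\rho>0$.
\end{proof}

\begin{proposition}\label{sync}
Let $G\subset I$ be compact. Suppose that $\ga(G)$ lies on an $L$-chord-arc arc and that $\mathcal H^1(\ga(G))\ge\theta\,d(I)$. Then
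$$|G|\ge c|I|,\qquad\int_Gv\le C\,d(I),$$
where $c,C>0$ depend only on $K,L,\theta$.
\end{proposition}

\begin{proof}
In this proof constants may also depend on $L$. We use the closed dyadic subintervals of $I$. Let $\mathcal P_n$ consist of the intervals of generation $n$ that meet $G$, together with the maximal intervals of generation at most $n$ that miss $G$. We call the latter \emph{Whitney intervals}. The members of $\mathcal P_n$ cover $I$ and do not overlap.

We claim that if $Q_0$ has generation at most $n$ and meets $G$, then
\begin{equation}\label{whit}
\sum_{Q\in\mathcal P_n,\ Q\subset Q_0}d(Q)\lesssim d(Q_0).
\end{equation}
Mark one point of $G$ in each interval $Q\subset Q_0$ of generation $n$ that meets $G$. The marked points cut $Q_0$ into intervals $V$, and $\sum_Vd(V)\lesssim d(Q_0)$ by Lemma \ref{order}. An interval $Q$ of the first kind is covered by the intervals $V$ adjacent to its marked point, and each $V$ is used at most four times. So these $Q$ contribute $\lesssim d(Q_0)$.

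A Whitney interval $Q\subset Q_0$ lies in a single $V$. Its parent lies in $Q_0$ and meets $G$, so it contains a marked point, and hence an endpoint of $V$. Thus $V$ contains a bounded number of Whitney intervals of each length. By Lemma \ref{qs}(c) they contribute $\lesssim d(V)$ in total. This proves \eqref{whit}.

Define the weight
$$w_n=\sum_{Q\in\mathcal P_n}m(Q)\mathbf 1_Q.$$
On a dyadic interval $Q_0$, either $w_n$ is constant almost everywhere or \eqref{whit} applies. In the second case Lemma \ref{qs}(a) gives
$$\frac1{|Q_0|}\int_{Q_0}w_n\lesssim m(Q_0)\lesssim\operatorname*{ess\,inf}_{Q_0}w_n.$$
So $w_n$ is a dyadic $A_1$ weight, uniformly in $n$, and $\int_Iw_n\lesssim d(I)$. By the reverse H\"older inequality there is $\tau=\tau(K,L)>0$ such that
$$\int_Ew_n\lesssim(|E|/|I|)^\tau d(I)\qquad\text{for all measurable }E\subset I.$$

Let $G_n$ be the union of the intervals $Q$ of generation $n$ that meet $G$. For each of them $\mathcal H^1(\ga(G\cap Q))\le L\,d(Q)$. Therefore $\int_{G_n}w_n\ge\theta\,d(I)/L$, and so $|G_n|\ge c|I|$. Since $G_n\downarrow G$, we get $|G|\ge c|I|$. Finally, $v_y\lesssim w_n$ on $G$ when $y^2=2^{-n}|I|$, by Lemma \ref{qs}(a). Monotone convergence gives $\int_Gv\lesssim d(I)$.
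\end{proof}

\subsection{Proof of Theorem \ref{main}}
Assume (i), and let
$$G=\{t\in I:\ t\ge a+\ep|I|/2,\ S(a,t)^2\le2\|\la\|_*^2/\ep\}.$$
This set is compact by Fatou's lemma, and $|G|\ge(1-\ep)|I|$ by Chebyshev's inequality. For $t\in G$ we have $m([a,t])\le2m(I)/\ep$, so $v(t)\le C\,m(I)$ by Lemma \ref{qs}(b). If $s<t$ are in $G$, then \eqref{turn} and Lemma \ref{qs}(a) give
\begin{equation}\label{bilip}
m(I)\lesssim m([s,t])\approx\frac{|\ga(t)-\ga(s)|}{t-s}\lesssim v(t).
\end{equation}
This proves (ii).

Assume (ii) with $\ep=1/2$. Extend $\ga|_G$ by MacManus's theorem, and let $\Sigma$ be the image of $I$ under the extension. This gives (iii).

Assume (iii). By Proposition \ref{sync} and Chebyshev's inequality, every interval $I$ has a subset of measure at least $c|I|$ on which $v\le C\,m(I)$. By Lemma \ref{qs}(a), there is a constant $N\ge1$ such that $m(Q)\le N\,m(I)$ for every dyadic $Q\subset I$ that meets this subset. The maximal dyadic intervals $Q\subset I$ with $m(Q)>N\,m(I)$ therefore have total length at most $(1-c)|I|$. Comparison with their parents shows that they satisfy $m(Q)\le2N\,m(I)$.

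Repeat the selection inside each of these intervals, $j$ times in all. Outside a set of measure at most $(1-c)^j|I|$, every dyadic $Q\ni t$ has $m(Q)\le(2N)^jm(I)$. At such points $v(t)\lesssim(2N)^jm(I)$. Since $m(I)\lesssim m([a,t])$, Lemma \ref{qs}(b) yields
$$|\{t\in I:S(a,t)^2>C'j\}|\le(1-c)^j|I|,\qquad j\ge1.$$
Summing over $j$ proves (i). \qed

\subsection{Proof of Corollary \ref{decomp}}
By Lemma \ref{qs}(b), for $t>0$ we have $S(t)<\infty$ exactly when $v(t)<\infty$. By \eqref{bilip} with $I=[0,T]$, the map $\ga$ is bi-Lipschitz on each set $\{v\le N\}$. Hence $\ga(\{S<\infty\})$ is countably rectifiable, and it has positive length if and only if $|\{S<\infty\}|>0$.

Suppose that $\ga(\{S=\infty\})$ is not purely unrectifiable. It then contains a compact set $\ga(G)$ of positive length that lies on a Lipschitz graph. Proposition \ref{sync} gives $|G|>0$ and $\int_Gv<\infty$, although $v=\infty$ on $G$. This is a contradiction. \qed

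\section{The proof of Theorem \ref{ca}}\label{s6}

Part (i) follows from Theorem \ref{main} with $\Sigma=\ga(I)$. The other parts require estimates that are accurate to second order in $\si$. Constants in this section are absolute unless stated otherwise.

\subsection{Small Lip(1/2) norm}
In this subsection we assume that $\si$ is less than a small absolute constant, so that $\la$ generates a slit. Use the notation of the proof of Theorem \ref{speed}. As long as $Y^2\ge2u$, \eqref{Xbd} gives $k\le2\si^2$. By \eqref{odes} and continuity this persists for all $u$, and $4r(1-2\si^2)\le Y^2\le4r$. Letting $y\to0$, we get
\begin{equation}\label{flat}
\im\ga_a(t)=2\sqrt{t-a}\,(1+O(\si^2)),\qquad\re\ga_a(t)=O(\si\sqrt{t-a}).
\end{equation}

\begin{lemma}\label{exc}
Let $I'=[a+h,a+2h]\subset[0,T]$ with $a\ge0$. Then
$$e(\ga(I'))+\si^2\approx e(\ga_a(I'))+\si^2.$$
\end{lemma}

\begin{proof}
Differentiate \eqref{flow}, with $t=a$, at $z=iy$. This gives
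$$\frac{iyF_a''(iy)}{F_a'(iy)}=\int_0^a\frac{4y\,\partial_zZ}{(Z/i)^3}\,du.$$
Here $|\arg(Z/i)|\lesssim\si$ and $|Z|^2\approx r$. Thus $\re(2/Z^2)\le0$ and $|\im(2/Z^2)|\lesssim\si/r$. It follows that $|\partial_zZ|\le1$ and $|\arg\partial_zZ|\lesssim\si\log(4r/y^2)$. Taking imaginary parts,
$$|y\,\partial_y\arg F_a'(iy)|\lesssim\si\int_{y^2/4}^\infty y\,r^{-3/2}\big(1+\log(4r/y^2)\big)\,dr\lesssim\si.$$
By \eqref{flat} and Koebe's theorem, $\arg F_a'$ therefore oscillates by $O(\si)$ on $\ga_a(I')$, and the values of $|F_a'|$ on this arc are comparable.

The two arcs $\ga_a(I')$ and $\ga(I')=F_a(\ga_a(I'))$ are either both rectifiable or both of excess $1$. A rectifiable arc $A$ with unit tangent $\tau$ satisfies
\begin{equation}\label{excform}
e(A)=\min_{|\nu|=1}\frac1{2\ell(A)}\int_A|\tau-\nu|^2\,ds.
\end{equation}
The lemma follows by a change of variables.
\end{proof}

\begin{lemma}\label{forward}
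If $\ep=\|\la\|_*$ is small enough, then $e_*(\ga)\lesssim\ep^2$.
\end{lemma}

\begin{proof}
Fix $I$. For this paragraph, redefine $\la$ to equal $\la(a)$ to the left of $a$. For $t\in I$ set
$$U(t)=\int_0^{|I|}\frac{|\la(t)-\la(t-u)|^2}{u^2}\,du\ge S(a,t)^2.$$
Let $Q\subset I$ be an interval. The part of the integral with $u<|Q|$ has mean at most $2\ep^2+\si^2$ on $Q$. The part with $u>|Q|$ oscillates on $Q$ by at most $\int_{|Q|}^\infty4\si^2|Q|^{1/2}u^{-3/2}du=8\si^2$. So the BMO norm of $U$ on $I$ and its mean on $I$ are both $O(\ep^2)$. By the John--Nirenberg inequality, $\|e^{U/2}-1\|_{L^3(I)}\lesssim\ep^2|I|^{1/3}$.

Theorems \ref{speed} and \ref{length}, with H\"older's inequality, now give
$$\ell(\ga_a(I))\le\int_I(t-a)^{-1/2}e^{U(t)/2}\,dt\le2\sqrt{|I|}\,(1+C\ep^2).$$
Combining this with \eqref{flat}, we obtain
\begin{equation}\label{rise}
\ell(\ga_a(I))-\im\ga_a(b)\lesssim\ep^2\sqrt{|I|}.
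\end{equation}
Length minus vertical rise is non-negative and additive, and it dominates length minus chord. So the right half of $I$ is mapped by $\ga_a$ to an arc of excess $O(\ep^2)$. By Lemma \ref{exc}, $e(\ga[s,b])\lesssim\ep^2$ whenever $b/2\le s<b$.

If $-b\le s\le b/2$, then $\Ga[s,b]$ has length $\gtrsim\sqrt b$, and \eqref{rise} with $a=0$ shows that its excess is $O(\ep^2)$. All other subarcs of $\Ga$ are reflections of those already considered.
\end{proof}

\begin{lemma}\label{backward}
If $e_0$ is small enough and $e(\ga(I'))\le e_0$ for all $I'\subset I$, then
$$\frac1{|I|}\int_IS(a,t)^2\,dt\lesssim e_0+\si^2.$$
\end{lemma}

\begin{proof}
Let $I'=[a+h,a+2h]\subset I$. By \eqref{flat}, the chord of $\ga_a(I')$ is $2(\sqrt{2h}-\sqrt h)(1+O(\si^2))$. By Lemma \ref{exc}, its excess is $O(e_0+\si^2)$. Summing the lengths over $h=2^{-j}|I|$, $j\ge1$, we get
$$\int_Iv(a,t)\,dt=\ell(\ga_a(I))\le2\sqrt{|I|}\,\big(1+C(e_0+\si^2)\big).$$
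On the other hand, $v(a,t)\ge(t-a)^{-1/2}+c|I|^{-1/2}S(a,t)^2$ by Theorem \ref{speed}. Integrate and compare.
\end{proof}

\subsection{From small excess to small Lip(1/2) norm}

\begin{lemma}\label{lip}
If $e_*(\ga)$ is small enough, then $\si\lesssim\sqrt{e_*(\ga)}$. If $\ga$ is asymptotically smooth, then $|\la(t)-\la(s)|=o(\sqrt{|t-s|})$ uniformly as $|t-s|\to0$.
\end{lemma}

\begin{proof}
Let $\eta=\sqrt{e_*(\ga)}$ be small. It suffices to prove that
\begin{equation}\label{angle}
|\arg\ga_a(t)-\pi/2|\lesssim\eta,\qquad0<a<t.
\end{equation}
Indeed, $Z(u)=\ga_{t-u}(t)$ satisfies the first equation in \eqref{flow} with $z=0$, and $|Z|\approx\sqrt u$ by \eqref{cone}. So \eqref{angle} gives $\xi=X+\int2X/|Z|^2=O(\eta\sqrt u)$.

Put $z_0=\ga(a)$ and $z=\ga(t)$. Let $\omega$ be harmonic measure for $H_a$ at $z$, and define
$$\Lambda(\zeta)=1+\Big|\log\Big|\frac{\zeta-z_0}{z-z_0}\Big|\Big|+\Big|\log\Big|\frac{\zeta-\bar z_0}{z-\bar z_0}\Big|\Big|.$$
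Transport the two quotients to the unit disc, with $z$ corresponding to $0$. They and their reciprocals are univalent, omit $0$, and equal $1$ at the origin. By Prawitz's theorem \cite{D} they are uniformly bounded in $H^{1/3}$. Hence their logarithms lie in $H^2$, and
\begin{equation}\label{logs}
\int\Lambda^2\,d\omega\lesssim1.
\end{equation}

Let $\psi(s)$ be a continuous branch of $\arg(z_0-\Ga(s))$ for $-T\le s<a$. A subarc $A$ of $\Ga$ stays within $C\eta\,\ell(A)$ of its chord. So $\psi$ changes by $O(\eta)$ while the length of $\Ga[s,a]$ is halved, and
\begin{equation}\label{psi}
|\psi(s)-\psi(s')|\lesssim\eta\Big(1+\Big|\log\frac{|\Ga(s)-z_0|}{|\Ga(s')-z_0|}\Big|\Big).
\end{equation}
Since $|\bar z-z_0|\ge|z-z_0|$, we can choose $s_0\in[-t,a)$ with $|\Ga(s_0)-z_0|=|z-z_0|$. The bound on the excess of $\Ga[s_0,t]$ gives $\arg(z-z_0)\equiv\psi(s_0)+O(\eta)$ modulo $2\pi$.

Consider the harmonic function
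$$\Theta(\zeta)=\arg\frac{(\zeta-z_0)(\zeta-\bar z_0)}{(g_a(\zeta)-\la(a))^2},\qquad\zeta\in H_a,$$
normalized by $\Theta(\infty)=0$. It is the Poisson integral of its boundary values, by the $H^2$ property above. The denominator is positive on $\partial H_a\setminus\{z_0\}$. By continuity, $\Theta=0$ on $\R$, and $\Theta(\ga(s))=\psi(s)-\psi(-s)$ on both sides of the slit. Evaluating $\Theta$ at $z$, we find that, modulo $2\pi$,
$$2\arg\ga_a(t)-\pi\equiv\arg(z-z_0)-\psi(-t)-\Theta(z)\equiv O(\eta)+\int\Delta\,d\omega,$$
where
$$\Delta=\psi(s_0)-\psi(-t)\ \text{ on }\R,\qquad
\Delta(\ga(s))=[\psi(s_0)-\psi(s)]-[\psi(-t)-\psi(-s)].$$
By \eqref{psi} we have $|\Delta|\lesssim\eta\Lambda$; on $\R$ this uses $|\zeta-z_0|=|\zeta-\bar z_0|$. Now \eqref{logs} gives \eqref{angle}.

Suppose next that $\ga$ is asymptotically smooth, and allow the constants to depend on $\ga$. It suffices to show that the left side of \eqref{angle} tends to $0$ uniformly as $t-a\to0$. Since $\ga$ is chord-arc, \eqref{psi} holds with $\eta=1$, so $|\Delta|\lesssim\Lambda$. The error in $\arg(z-z_0)\equiv\psi(s_0)$ tends to $0$.

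We claim that for every $\ep>0$ there is $\rho>0$ such that $|\Delta(\zeta)|\le\ep\Lambda(\zeta)$ whenever $z,\zeta\in B(z_0,\rho)$. Choose first $\rho_0$ small, and then $\rho\ll\ep\rho_0$. If $\im z_0\le\rho_0$, all the points involved lie on one short subarc of $\Ga$, where \eqref{psi} holds with a small $\eta$. If $\im z_0>\rho_0$, then $\zeta=\ga(s)$ for some $s$, and the first bracket in $\Delta$ is estimated in the same way. The second bracket is the angle under which an arc of length $O(\rho)$ is seen from distance at least $\rho_0$. This proves the claim.

By \eqref{logs}, the $\omega$-measure of the complement of $B(z_0,\rho)$ tends to $0$ uniformly as $|z-z_0|\to0$. The Cauchy--Schwarz inequality and \eqref{logs} then give $\int|\Delta|\,d\omega\to0$.
\end{proof}

\subsection{Conclusion of the proof}
If $\|\la\|_*$ is small, so is $\si$, and Lemma \ref{forward} gives $e_*(\ga)\lesssim\|\la\|_*^2$. If $e_*(\ga)$ is small, Lemmas \ref{lip} and \ref{backward} give $\|\la\|_*^2\lesssim e_*(\ga)$. This proves (ii).

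For (iii), given $h>0$, let $a_j=jh/4$. Every sufficiently short interval lies either in $[0,h]$ or in one of the finitely many intervals $[a_j+h/4,a_j+h]\cap[0,T]$. The map $g_{a_j}$ is conformal near $\ga[a_j+h/4,T]$. By \eqref{excform}, it changes the excess of short subarcs there by $o(1)$.

Let $\la$ be vanishing regular, and let $\ep>0$ be small. Choose $h$ so that the restriction of $\la$ to any interval of length $h$ has $\|\cdot\|_*$-norm at most $\ep$. By (ii), each such restriction generates a slit with $e_*\lesssim\ep^2$. Concatenating, we see that $\la$ generates a slit. By the preceding paragraph, all sufficiently short subarcs of its double have excess $O(\ep^2)$. So the slit is asymptotically smooth.

Conversely, let $\ga$ be asymptotically smooth. By Lemma \ref{lip} we can choose $h$ so that $\la$ has Lip(1/2) norm at most $\ep$ on intervals of length $h$. Apply Lemma \ref{backward} to the slits $\ga_{a_j}$, run for time at most $h$. It gives $|I|^{-1}\int_IS(a,t)^2dt\lesssim\ep^2$ for all sufficiently short $I$. Together with (i), this shows that $\la$ is vanishing regular. \qed

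\section{Two counterexamples}\label{s7}

Both examples come from one construction. Let $B=10^4$ and $\phi(t)=\dist(t,\mathbb Z)$. Let $E_1\supset E_2\supset\cdots$ be subsets of $[0,1]$, where $E_n$ is a union of $B$-adic intervals of length $B^{-n}$. Let $c_n>0$ satisfy $c_n/2\le c_{n+1}\le c_n$, and set
$$\la(t)=\sum_{n\ge1}c_nB^{-n/2}\phi(B^nt)\mathbf 1_{E_n}(t).$$
With $u=|t-s|$ and $\kappa_n(u)=\min\{(B^nu)^{1/2},(B^nu)^{-1/2}\}$, we have
\begin{equation}\label{incr}
|\la(t)-\la(s)|\le\sqrt u\sum_nc_n\kappa_n(u)\big(\mathbf 1_{E_n}(t)+\mathbf 1_{E_n}(s)\big).
\end{equation}
Thus $\si\lesssim c_1$, and $\la$ generates a quasi-slit when $c_1=\ep$ is small.

Call $n$ \emph{active} at $t$ if $[t-B^{-n}/2,t]\subset E_n$. In that case there is a set of $u\in[B^{-n}/16,B^{-n}/2]$, of measure at least $B^{-n}/4$, on which the $n$-th term of $\la(t)-\la(t-u)$ has modulus at least $c_nB^{-n/2}/16$. For such $u$ the other terms add up to less than $c_nB^{-n/2}/32$. These ranges of $u$ are disjoint for different $n$, so
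\begin{equation}\label{low}
S(t)^2\ge2^{-10}\sum_{n\text{ active at }t}c_n^2.
\end{equation}

The first example concerns moduli of continuity. Suppose that a driving function has modulus $O(\sqrt u\,(\log(1/u))^{-\beta})$ with $\beta>1/2$. It is then vanishing regular, so its trace is asymptotically smooth. This fails completely for $\beta=1/2$. Take $E_n=[0,1]$ and $c_n=\ep/\sqrt n$. By \eqref{incr}, $\la$ has that modulus with $\beta=1/2$. By \eqref{low}, $S(t)=\infty$ for all $t>0$. The trace is purely unrectifiable by Corollary \ref{decomp}.

The second example shows that smallness of $\|\la\|_*$ in Theorem \ref{ca}(ii) cannot be replaced by its finiteness together with smallness of $\si$. Take $c_n=\ep$, and let $N$ be a large integer. Let $E_n$ be the set of $t$ whose base $B$ digits in positions $N,2N,\dots,\lfloor n/N\rfloor N$ are all non-zero. By \eqref{incr} and the Cauchy--Schwarz inequality,
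$$\int_IS(a,t)^2\,dt\lesssim\ep^2\sum_n|E_n\cap I|\min\{1,(B^n|I|)^{1/2}\}\lesssim\ep^2NB\,|I|.$$
The last step holds because, below the scale $|I|$, the sets $E_n$ lose the fraction $1/B$ of their measure every $N$ generations. So $\la$ is regular.

On the other hand, $|E_{jN}|=(1-1/B)^j$. If $t\in E_{jN}$, an index $n\le jN$ is active whenever the digit in position $n+1$ exceeds $B/2$. By the law of large numbers, for large $j$ at least $jN/4$ indices are active on half of $E_{jN}$. There $S^2\ge2^{-12}\ep^2jN$, by \eqref{low}. If $N$ is large in terms of $\ep$, it follows that $\mathcal E(1/36)=\infty$. Since $\si\le1$ for small $\ep$, Corollary \ref{explicit} shows that the trace is not rectifiable. By Theorem \ref{main}, it nevertheless contains uniform big pieces of chord-arc curves.

\begin{thebibliography}{BHHLN}
\bibitem[AZ]{AZ} K. Astala and M. Zinsmeister, \emph{Teichm\"uller spaces and BMOA}, Math. Ann. \textbf{289} (1991).
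\bibitem[BJ]{BJ} C. Bishop and P. Jones, \emph{Harmonic measure, $L^2$ estimates and the Schwarzian derivative}, J. Anal. Math. \textbf{62} (1994).
\bibitem[BHHLN]{BHHLN} S. Bortz, J. Hoffman, S. Hofmann, J. L. Luna-Garcia and K. Nystr\"om, \emph{On big pieces approximations of parabolic hypersurfaces}, arXiv:2102.11912.
\bibitem[BHMN]{BHMN} S. Bortz, S. Hofmann, J. M. Martell and K. Nystr\"om, \emph{Solvability of the $L^p$ Dirichlet problem for the heat equation is equivalent to parabolic uniform rectifiability in the case of a parabolic Lipschitz graph}, Invent. Math. \textbf{239} (2025), 165--217.
\bibitem[CM]{CM} L. Carleson and N. Makarov, \emph{Some results connected with Brennan's conjecture}, Ark. Mat. \textbf{32} (1994).
\bibitem[DJ]{DJ} G. David and D. Jerison, \emph{Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals}, Indiana Univ. Math. J. \textbf{39} (1990).
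\bibitem[D]{D} P. Duren, \emph{Univalent Functions}, Springer, 1983.
\bibitem[FS]{FS} P. Friz and A. Shekhar, \emph{On the existence of SLE trace: finite energy drivers and non-constant $\kappa$}, Probab. Theory Related Fields \textbf{169} (2017).
\bibitem[La]{La} G. Lawler, \emph{Conformally Invariant Processes in the Plane}, Amer. Math. Soc., 2005.
\bibitem[LM]{LM} J. Lewis and M. Murray, \emph{The method of layer potentials for the heat equation in time-varying domains}, Mem. Amer. Math. Soc. \textbf{114} (1995).
\bibitem[Li]{Li} J. Lind, \emph{A sharp condition for the Loewner equation to generate slits}, Ann. Acad. Sci. Fenn. Math. \textbf{30} (2005).
\bibitem[LT]{LT} J. Lind and H. Tran, \emph{Regularity of Loewner curves}, Indiana Univ. Math. J. \textbf{65} (2016).
\bibitem[Mac]{Mac} P. MacManus, \emph{Bi-Lipschitz extensions in the plane}, J. Anal. Math. \textbf{66} (1995).
\bibitem[MR]{MR} D. Marshall and S. Rohde, \emph{The Loewner differential equation and slit mappings}, J. Amer. Math. Soc. \textbf{18} (2005).
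\bibitem[P]{P} Ch. Pommerenke, \emph{On univalent functions, Bloch functions and VMOA}, Math. Ann. \textbf{236} (1978).
\bibitem[RTZ]{RTZ} S. Rohde, H. Tran and M. Zinsmeister, \emph{The Loewner equation and Lipschitz graphs}, Rev. Mat. Iberoam. \textbf{34} (2018).
\bibitem[RW]{RW} S. Rohde and Y. Wang, \emph{The Loewner energy of loops and regularity of driving functions}, Int. Math. Res. Not. (2021).
\bibitem[STW]{STW} A. Shekhar, H. Tran and Y. Wang, \emph{Remarks on Loewner chains driven by finite variation functions}, Ann. Acad. Sci. Fenn. Math. \textbf{44} (2019).
\bibitem[St]{St} R. Strichartz, \emph{Bounded mean oscillation and Sobolev spaces}, Indiana Univ. Math. J. \textbf{29} (1980).
\bibitem[Wa]{Wa} Y. Wang, \emph{Equivalent descriptions of the Loewner energy}, Invent. Math. \textbf{218} (2019).
\bibitem[Wo]{Wo} C. Wong, \emph{Smoothness of Loewner slits}, Trans. Amer. Math. Soc. \textbf{366} (2014).
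\end{thebibliography}
\end{document}
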